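\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}

\begin{document}

\title{Small cancellation groups and uniform exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a single constant $\varepsilon>0$ bounds from below the exponential growth rate of every non-elementary finitely generated subgroup of every classical $C'(1/6)$ group, with respect to every finite generating set. This settles, for $C'(1/6)$ groups, the problem of whether the growth rates of non-elementary hyperbolic groups have a common positive lower bound. The presentation may be infinite and may contain proper powers. In particular, finitely generated, infinitely presented $C'(1/6)$ groups have uniform exponential growth. A common bound was previously known under the stronger condition $C''(\lambda)$, for sufficiently small $\lambda$.
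\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a group with a finite generating set $S$, and let $B_S(n)$ be the set of products of at most $n$ elements of $S\cup S^{-1}$. The \emph{exponential growth rate} of $(H,S)$ is
\[
\lambda(H,S)=\lim_{n\to\infty}\tfrac1n\log|B_S(n)|,
\]
and $H$ has \emph{uniform exponential growth} if $\inf_S\lambda(H,S)>0$. Answering a question of Gromov, Wilson showed that exponential growth need not be uniform \cite{Wil}. Sauer and Schesler recently found examples that are finitely presented, and others that are acylindrically hyperbolic \cite{SS}.

Stronger forms of negative curvature do force uniformity. Call a group \emph{non-elementary} if it is not virtually cyclic. Uniform exponential growth was proved for non-elementary hyperbolic groups by Koubi \cite{Kou}, for their non-elementary subgroups by Arzhantseva and Lysenok \cite{AL}, and for many hierarchically hyperbolic groups by Abbott, Ng, and Spriano \cite{ANS}. In each case the lower bound depends on the ambient group. It is an open problem whether one bound serves for all non-elementary hyperbolic groups; see \cite[Question~2.1]{Osi} and the discussion in \cite{SS}.

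Small cancellation groups are a basic test case for this problem. The closest earlier result is due to Legaspi and Steenbock \cite{LeS}, who obtained a common bound for $C''(\lambda)$ groups with $\lambda$ sufficiently small. That condition compares every piece with the \emph{shortest} relator, so the presentation can be studied at a single scale. The usual condition $C'(1/6)$ compares a piece only with the relators that contain it, and allows relators and pieces at all scales. To our knowledge, a common bound was not known for $C'(\lambda)$ groups for any value of $\lambda$. We prove one for $\lambda=1/6$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\varepsilon>0$ with the following property. Let $G$ be a group with a $C'(1/6)$ presentation, finite or infinite, and let $S\subseteq G$ be finite. Then either $\langle S\rangle$ is virtually cyclic, or
\[
|B_S(n)|\ge e^{\varepsilon n}\qquad\text{for all } n\ge0.
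\]
\end{theorem}

The constant is effective. It does not depend on the number of generators, the lengths of the relators, the orders of torsion elements, or the set $S$.

\subsection{Groups with uniform exponential growth}
Finitely generated, infinitely presented $C'(1/6)$ groups are acylindrically hyperbolic \cite{GS}. By \cite{SS}, this alone does not imply uniform exponential growth. The following consequence appears to be new even with a bound that is allowed to depend on the group.

\begin{coro}\label{cor:ueg}
Every non-elementary finitely generated $C'(1/6)$ group has uniform exponential growth. More generally, if a finitely generated group $H$ has a homomorphism with non-elementary image to a $C'(1/6)$ group, then $\lambda(H,S)\ge\varepsilon$ for every finite generating set $S$.
\end{coro}

There is also a Riemannian consequence, which needs no curvature assumption.

\begin{coro}\label{cor:entropy}
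Let $Y$ be a closed connected Riemannian manifold whose fundamental group has a homomorphism with non-elementary image to a $C'(1/6)$ group. Then its volume entropy satisfies $h(Y)\operatorname{diam}(Y)\ge\varepsilon/2$.
\end{coro}

\begin{ex}
The same constant $\varepsilon$ applies to the following groups.
\begin{enumerate}
\item Random groups at any density below $1/12$, and all their non-elementary finitely generated subgroups. These presentations are $C'(1/6)$ with overwhelming probability \cite{Oll}.
\item The groups produced by the Rips construction \cite{Rip}, and their non-elementary finitely generated subgroups. These subgroups need not be finitely presented.
\end{enumerate}
\end{ex}

\subsection{Short free semigroups}
The usual way to bound growth is to find two short words that generate a free semigroup. This cannot prove Theorem~\ref{thm:main}. A construction of Jankiewicz \cite{Jan} gives, for every $M$, a non-elementary two-generator $C'(1/6)$ group in which no two words of length at most $M$ generate a free semigroup. We show in Theorem~\ref{thm:technical} that in the absence of a short free semigroup there are short elements $a,b$ for which exponentially many products $a^{e_1}b^{e_2}a^{e_3}\cdots$, with bounded exponents, are distinct.

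The problem for general hyperbolic groups remains open. Our proof uses both the metric condition and the fact that relators are cycles, so it also leaves the following question.

\begin{question}
Does Theorem~\ref{thm:main} hold for $C(7)$ groups, or for graphical $C'(1/6)$ groups?
\end{question}

\subsection{About the proof of Theorem~\ref{thm:main}}
The plan resembles that of Abbott, Ng, and Spriano \cite{ANS}. They attach to a generator the domains on which it acts loxodromically, and move these domains by short words. Either two of the resulting domains are in a position that allows ping-pong, or the domains are invariant and constrain the whole group.

We use two kinds of domains. At the top level is the nerve $W$ of the relator cycles in the Cayley graph, which is hyperbolic with an absolute constant. Translation lengths on $W$ have no absolute lower bound, because a relator may contain a high power of a short word. The same phenomenon obstructs acylindricity in \cite{CG,AH}. We show that an element which moves too slowly on $W$ has a domain of its own: a convex line or cycle in the Cayley graph, which we call a \emph{rail}. Elements of small finite order are treated separately.

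We then move the rail by the generators. If it is invariant, the group is virtually cyclic. Otherwise we examine the paths joining it to a translate. In the first case, every bridge between the two rails contains at least a sixth of some relator. We then construct a short word with definite translation length on $W$, and apply a result of Breuillard and Fujiwara \cite{BF}. In the second case, some joining path contains less than a sixth of every relator. We then build paths that alternate between rails and joining paths. At each moment at most one relator threatens to be followed too far, and the next exponent can be chosen to leave it.

The idea of counting words that avoid long subwords of relators goes back to Adian's work on Burnside groups \cite{Adi}, and is used for uniform growth in \cite{CS,LeS}. Proposition~\ref{prop:taut} is modelled on a distance formula of Gruber and Sisto \cite[Proposition~3.6]{GS}.

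\medskip
\noindent{\bf Organization:} Section~\ref{sec:background} collects the facts we need about growth, small cancellation, and the nerve. Section~\ref{sec:structure} gives criteria for definite translation length and introduces rails. Section~\ref{sec:proof} proves Theorem~\ref{thm:main} and its corollaries.

\section{Background and past results}\label{sec:background}

\subsection{Uniform exponential growth}
We write $|g|_S$ for word length with respect to $S$. Ball sizes are submultiplicative, so $\lambda(\langle S\rangle,S)$ is the infimum of $\frac1n\log|B_S(n)|$. This gives the following.

\begin{obs}\label{obs:count}
If $|B_S(Nn)|\ge q^n$ for all $n$, then $|B_S(n)|\ge q^{n/N}$ for all $n$.
\end{obs}

\subsection{Finding free semigroups}
For an isometry $g$ of a metric space, let $\tau(g)=\lim_n d(o,g^no)/n$ be its stable translation length.

\begin{prop}[{\cite[Proposition~11.1]{BF}}]\label{prop:BF}
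Let $g,h$ be loxodromic isometries of a geodesic $\delta$--hyperbolic space, with different fixed point sets in the boundary. If $\tau(g),\tau(h)>10000\delta$, then some pair in $\{g^{\pm1},h^{\pm1}\}$ generates a free semigroup.
\end{prop}

\subsection{Small cancellation}
Let $G=\langle X\mid\mathcal R\rangle$, where $\mathcal R$ is a set of cyclically reduced words closed under inversion and cyclic permutation. A \emph{piece} is a common prefix of two distinct elements of $\mathcal R$. The presentation is $C'(1/6)$ if $|p|<|r|/6$ whenever a piece $p$ is a prefix of $r\in\mathcal R$.

\medskip
\noindent{\bf Standing assumption.} Until the proof of Theorem~\ref{thm:main} in Section~\ref{sec:applications}, the presentation is finite and $C'(1/6)$. We assume that there are no relators of length one and that every generator occurs in a relator. This loses nothing. A generator that is a relator can be deleted, and if $x$ occurs in no relator we can add a new generator $y$ and the relator $xy$.
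\medskip

Let $\Gamma$ be the Cayley graph, with one edge of length one for each pair $(g,x)\in G\times X$. The action of $G$ on $\Gamma$ is free. A \emph{path} is an edge path without backtracking, and $|P|$ is the length of $P$. A \emph{cell} is the image in $\Gamma$ of a closed path labelled by a relator. Every edge lies in a cell. A subgraph is \emph{convex} if it contains every geodesic between two of its vertices.

\begin{lemma}[{\cite[Section~6]{OP}, \cite[Lemma~2.15]{GS}}]\label{lem:cells}
The following hold.
\begin{enumerate}
\item Every cell $R$ is an embedded cycle and is convex. We write $|R|$ for its length.
\item If distinct cells $R,R'$ meet, then $R\cap R'$ is an arc, possibly a point, of length less than $|R|/6$.
\item Three cells that meet pairwise have a common point.
\end{enumerate}
\end{lemma}

A non-trivial element of finite order is conjugate to a power of a root of a relator \cite[Theorem~V.10.1]{LyS}. It therefore preserves a cell and acts on it as a rotation. Since the action is free, cell stabilizers are finite.

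\begin{defn}
A path is \emph{heavy} if it lies in a cell $R$ and has length at least $|R|/6$. A path is \emph{thin} if it has no heavy subpath. It is \emph{taut} if every subpath lying in a cell $R$ has length at most $|R|/2$.
\end{defn}

Geodesics are taut. Lemma~\ref{lem:cells}(2) has the following consequence.

\begin{obs}\label{obs:heavy}
A heavy path lies in exactly one cell. Hence at most one cell contains a heavy initial subpath of a given path, and at most one contains a heavy terminal subpath.
\end{obs}

Give a path lying in a cell $R$ \emph{weight} $3$ if it is longer than $\frac56|R|$. Otherwise give it weight $2$ if it is longer than $\frac46|R|$, and otherwise weight $1$ if it is longer than $\frac36|R|$. We use Greendlinger's lemma in the following form.

\begin{theorem}[{\cite[Theorem~V.4.5]{LyS}}]\label{thm:greendlinger}
Let $Q$ be a non-trivial closed path with cyclically reduced label. Then either $Q$ runs once around a cell, or the cyclic path $Q$ has non-overlapping subpaths, each lying in a cell, whose weights sum to at least $6$.
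\end{theorem}

We will apply this to polygons with taut sides. A subpath of positive weight must then contain a corner in its interior, and each corner is interior to at most one of the subpaths.

\begin{lemma}\label{lem:bigon}
Let $\alpha,\alpha'\le\frac12$ satisfy $\alpha+\alpha'\le\frac56$, and let $P,P'$ be paths with the same initial and terminal points. Suppose that, for each cell $R$, every subpath of $P$ in $R$ has length less than $\alpha|R|$, and every subpath of $P'$ in $R$ has length at most $\alpha'|R|$. Then $P=P'$.
\end{lemma}

\begin{proof}
Otherwise the cyclic reduction of $PP'^{-1}$ is a non-trivial closed path made of a subpath of $P$ and a subpath of $P'^{-1}$, one of which may be trivial. It cannot run once around a cell, since $\alpha+\alpha'<1$. It has at most two corners. So Theorem~\ref{thm:greendlinger} gives two subpaths of weight $3$, each containing exactly one corner in its interior. But such a subpath, lying in a cell $R$, has length less than $(\alpha+\alpha')|R|\le\frac56|R|$.
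\end{proof}

\subsection{The nerve}
Let $W$ be the graph whose vertices are the cells, with distinct cells adjacent when they meet. The group $G$ acts properly and cocompactly on $W$. The graph $W$ is the $1$--skeleton of the nerve of the cells, a complex introduced by Wise. Our presentation satisfies $C(7)$, so the nerve is $7$--systolic \cite[Theorem~7.12]{OP}. We need three properties of such complexes \cite[Theorem~2.1, Corollary~1.5, Lemma~7.7]{JS}.
\begin{enumerate}[(W1)]
\item $W$ is $\delta$--hyperbolic for an absolute constant $\delta>0$.
\item $W$ has no induced cycle of length $4$, $5$, or $6$.
\item Fix a vertex $o$, and let $\sigma$ be a clique whose vertices are all at distance $n+1$ from $o$. The vertices at distance $n$ from $o$ that are adjacent to every vertex of $\sigma$ form a non-empty clique $\pi(\sigma)$.
\end{enumerate}
From now on, $\tau$ denotes translation length on $W$.

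\section{Structural results}\label{sec:structure}

We begin with a local criterion for making progress in $W$. An infinite sequence of cells $R_0,R_1,\dots$, in which consecutive cells are adjacent, is \emph{straight} if
\begin{enumerate}[(S1)]
\item $R_{i-1}\cap R_{i+1}=\emptyset$ for all $i\ge1$, and
\item no cell meets four consecutive terms.
\end{enumerate}

\begin{lemma}\label{lem:straight}
A straight sequence satisfies $d_W(R_0,R_n)\ge n/2$ for all $n$.
\end{lemma}

\begin{proof}
By (S1) and (W2), the cells $R_i$ and $R_{i+3}$ are disjoint. A cell meeting both of them would miss $R_{i+1}$ or $R_{i+2}$ by (S2), and so would create an induced cycle of length $4$ or $5$. Thus $d_W(R_i,R_{i+3})=3$.

Define the \emph{level} of a vertex to be its distance from $R_0$. Let $v_0,v_1,v_2,v_3$ be consecutive terms, with $v_0$ at level $n$ and $v_1$ at level $n+1$. It suffices to show that either $v_2$ has level $n+2$, or $v_2$ has level $n+1$ and $v_3$ has level $n+2$.

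The vertex $v_2$ cannot have level $n$, since $v_0$ and $v_2$ would then both lie in the clique $\pi(v_1)$. Suppose that it has level $n+1$, and choose $u\in\pi(\{v_1,v_2\})$. Then $u\ne v_0$, and $u$ is adjacent to $v_0$. If $v_3$ had level $n$, it would lie in $\pi(v_2)$ together with $u$. This would give $d_W(v_0,v_3)\le2$.

It remains to exclude that $v_3$ has level $n+1$. In that case choose $u'\in\pi(\{v_2,v_3\})$. Both $u$ and $u'$ lie in $\pi(v_2)$. Since $d_W(v_0,v_3)=3$, the vertex $u'$ is neither equal nor adjacent to $v_0$. Hence $u'$ is adjacent to $u$ and is not adjacent to $v_1$. So $v_0,v_1,v_2,u'$ is an induced path. As $u\neq v_0$, we have $n\ge1$, and we can choose $w\in\pi(\{v_0,u\})$ and $w'\in\pi(\{u,u'\})$. These are equal or adjacent, because both lie in $\pi(u)$. They have level $n-1$, so neither is adjacent to $v_1$ or $v_2$. A shortest path from $u'$ to $v_0$ with interior in $\{w,w'\}$ now completes an induced cycle of length $5$ or $6$, contrary to (W2).
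\end{proof}

The next lemma is our tool for checking straightness.

\begin{lemma}\label{lem:gap}
Let $R$ be a cell, and let $R^-,R^+$ be cells different from $R$. Let $\gamma$ be an arc of $R$ from a point of $R^-$ to a point of $R^+$, with $0<|\gamma|\le|R|/2$. Suppose that the first edge of $\gamma$ is not in $R^-$ and that its last edge is not in $R^+$. Then $R^-\cap R^+=\emptyset$, and every cell that meets all of $R^-,R,R^+$ contains $\gamma$. If $|\gamma|\ge|R|/6$, then $R$ is the only such cell.
\end{lemma}

\begin{proof}
The complementary arc $\gamma'$ has length at least $|R|/2$. The arcs $I^\pm=R\cap R^\pm$ have length less than $|R|/6$, so they are subarcs of $\gamma'$ at its two ends. They are therefore disjoint, and the part of $\gamma'$ between them is longer than $|R|/6$. Lemma~\ref{lem:cells}(3) gives $R^-\cap R^+=\emptyset$.

Suppose that a cell $U\ne R$ meets all three cells. By Lemma~\ref{lem:cells}, $U\cap R$ is an arc of length less than $|R|/6$ that meets both $I^-$ and $I^+$. It cannot join them inside $\gamma'$, so it contains $\gamma$. The last assertion follows from Observation~\ref{obs:heavy}.
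\end{proof}

We now give two ways of obtaining elements with definite translation length.

\begin{prop}\label{prop:taut}
Let $\ell\colon\mathbb R\to\Gamma$ be a taut bi-infinite path, and let $c\in G$ satisfy $c\ell(t)=\ell(t+\Lambda)$ for all $t$, where $\Lambda>0$. If no subpath of length $k\Lambda$ lies in a cell, then $\tau(c)\ge1/(2k)$.
\end{prop}

\begin{proof}
Put $q_0=0$. For $i\ge1$, choose a cell $R_i$ containing $\ell[q_{i-1},q_i]$, with the integer $q_i$ as large as possible. Then $0<q_i-q_{i-1}<k\Lambda$. Let $p_i$ be least such that $\ell[p_i,q_i]$ lies in $R_i$. Maximality of $q_i$ gives $q_{i-1}<p_{i+1}\le q_i$.

For $i\ge2$, Lemma~\ref{lem:gap} applies to the cells $R_{i-1},R_i,R_{i+1}$ and the arc $\gamma_i=\ell[q_{i-1},p_{i+1}]$. This proves (S1). Suppose that a cell $U$ meets $R_{i-1},\dots,R_{i+2}$. Then $U\ne R_i$, and $U$ contains $\gamma_i$ and $\gamma_{i+1}$. The arc $U\cap R_i$ is shorter than $|R_i|/6$ and contains both ends of $\ell[p_{i+1},q_i]$. The latter is an arc of $R_i$ of length at most $|R_i|/2$, so $U$ contains it too. Thus $U$ contains $\ell[q_{i-1},p_{i+2}]$. As $p_{i+2}>q_i$, this contradicts the choice of $R_i$. So the sequence $(R_i)$ is straight.

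Given $m\geq1$, choose $n$ with $q_{n-1}\le m\Lambda\le q_n$. Then $n\ge m/k$, and both $R_n$ and $c^mR_1$ contain $\ell(m\Lambda)$. Lemma~\ref{lem:straight} gives $d_W(R_1,c^mR_1)\ge(m/k-1)/2-1$. Divide by $m$ and let $m\to\infty$.
\end{proof}

\begin{lemma}\label{lem:rotation}
Let $A\ne B$ be cells. Suppose that $a$ rotates $A$, and $b$ rotates $B$, through between one third and one half of the length of the cell. Then $\tau(ab)\ge1$.
\end{lemma}

\begin{proof}
Let $A=Z_0,Z_1,\dots,Z_d=B$ be a geodesic in $W$, and put $c=ab$. Since $cZ_d=aZ_d$, the sequence
\[
Z_d,\dots,Z_1,\ Z_0=aZ_0,\ aZ_1,\dots,aZ_d
\]
and its translates by powers of $c$ form a path in $W$, which $c$ shifts by $2d$. This path is a concatenation of geodesics. Call the terms where they meet \emph{junctions}.

The arc $A\cap Z_1$ has length less than $|A|/6$. Hence it is joined to $A\cap aZ_1$ by an arc whose length lies in $(|A|/6,|A|/2]$ and which satisfies the hypotheses of Lemma~\ref{lem:gap}. So $Z_1\cap aZ_1=\emptyset$, and $A$ is the only cell meeting all of $Z_1,A,aZ_1$. The same argument applies at every junction, and (S1) follows.

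Suppose that a cell $U$ meets four consecutive terms. These cannot lie on a geodesic, so one of the middle two is a junction. Then $U$ equals that junction, which contradicts (S1). The path is therefore straight, and $\tau(c)\ge d\ge1$.
\end{proof}

Fix the constant $K=18^3$.

\begin{defn}
A \emph{rail} for $a\in G$ is an $a$--invariant convex subgraph $A\subseteq\Gamma$ such that:
\begin{enumerate}
\item $A$ is an embedded bi-infinite line or a cell, and $a$ translates along it by a distance $L>0$;
\item every path in $A$ of length at most $KL$ is thin.
\end{enumerate}
We call $L$ the \emph{period} of the rail.
\end{defn}

If the rail is a cell, then (2) says that $KL<|A|/6$. The next proposition assigns a domain to every non-trivial element.

\begin{prop}\label{prop:classification}
Let $s\in G$ be non-trivial. Then one of the following holds.
\begin{enumerate}[(i)]
\item $\tau(s)\ge1/(2K+4)$.
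\item For some $1\le m\le6K$, the element $s^m$ rotates a cell through between one third and one half of its length.
\item For some $1\le m\le6K$, the element $s^m$ has a rail.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose first that $s$ has finite order $n$, so that it rotates a cell $A$. If $n\le6K$, some power of $s$ rotates $A$ through $\lfloor n/2\rfloor/n$ of a turn, and (ii) holds. If $n>6K$, Dirichlet's approximation theorem gives $1\le m\le6K$ such that $s^m$ rotates $A$ through less than $1/(6K)$ of a turn. This rotation is non-trivial because $m<n$. By Lemma~\ref{lem:cells}, $A$ is a rail for $s^m$.

Now suppose that $s$ has infinite order. Choose a vertex $x$ minimizing $L=d(x,sx)$. Let $\ell$ be the concatenation of the $\langle s\rangle$--translates of a geodesic from $x$ to $sx$. By minimality, $\ell$ has no backtracking, and its subpaths of length at most $L$ are geodesics. No cell is preserved by $s$. If a subpath $\rho$ of $\ell$ lies in a cell $R$, then its overlap with $s\rho$ lies in $R\cap sR$. Hence
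\begin{equation}\label{eq:overlap}
|\rho|<L+|R|/6.
\end{equation}
We distinguish three possibilities.

\emph{The path $\ell$ is not taut.} Choose a cell $R$ and a maximal subpath $\rho=\ell[p,q]$ in $R$ with $|\rho|>|R|/2$. This subpath is not a geodesic, so $|\rho|>L$. It contains a geodesic of length $L$, so $L\le|R|/2$. By \eqref{eq:overlap}, the arc $\gamma=\ell[q-L,p+L]$ satisfies
\[
|R|/6<|\rho|-2(|\rho|-L)=|\gamma|<L\le|R|/2.
\]
By maximality of $\rho$, Lemma~\ref{lem:gap} applies to $s^{-1}R,R,sR$ and $\gamma$. It gives (S1) for the sequence $(s^iR)$. It also shows that a cell meeting four consecutive terms would equal both of the middle ones, which is impossible. So the sequence is straight, and $\tau(s)\ge1/2$.

\emph{The path $\ell$ is taut and has a heavy subpath $\mu$ with $|\mu|\le KL$.} Let $R$ be the cell containing $\mu$. Every subpath of length $(K+2)L$ contains $s^i\mu$ and $s^{i+1}\mu$ for some $i$. A cell containing such a subpath would equal both $s^iR$ and $s^{i+1}R$, so there is none. Proposition~\ref{prop:taut} gives (i).

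\emph{Every subpath of length at most $KL$ is thin.} Let $\rho$ be a subpath lying in a cell $R$. Either $|\rho|\le KL$ and $|\rho|<|R|/6$, or \eqref{eq:overlap} gives $(1-1/K)|\rho|<|R|/6$. In both cases $|\rho|<|R|/3$. Apply Lemma~\ref{lem:bigon} with $\alpha=\frac13$ and $\alpha'=\frac12$. It shows that each finite subpath of $\ell$ is the only taut path between its endpoints. So $\ell$ is embedded and convex, and its image is a rail for $s$.
\end{proof}

We finish the section by describing how two disjoint rails $A,B$ can be joined. A \emph{bridge} is a geodesic with one end on each rail and with interior disjoint from $A\cup B$.

Suppose that both rails have period $L$, and fix a bridge $\beta$. Parametrize the rails by arclength, periodically in the case of cells, so that $\beta$ runs from $A(0)$ to $B(0)$. We write $A[s,t]$ for the corresponding path in $A$.

\begin{lemma}\label{lem:exit}
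Among all bridges from $A(s)$ to $B(t)$ with $|s|,|t|\le KL$, at most one non-zero value of $s$ occurs, and at most one non-zero value of $t$ occurs.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $s$. Let $\beta'$ be such a bridge with $s\ne0$, and put $\sigma=A[0,s]$. We claim that some cell contains $\sigma$, the first edge of $\beta'$, and a heavy initial subpath of $\beta$.

The claim implies the lemma. Indeed, by Observation~\ref{obs:heavy} this cell does not depend on $\beta'$. It is a cycle that joins $A$ at $A(0)$ and next leaves $A$ at $A(s)$, so it determines $s$.

If $\beta$ and $\beta'$ are disjoint, let $Q$ be the quadrilateral with sides $\sigma,\beta',B[t,0],\beta^{-1}$. If they meet, let $z$ be the first point of $\beta'$ on $\beta$, and let $Q$ be the triangle formed by $\sigma$ and the initial subpaths of $\beta'$ and $\beta$ ending at $z$. In both cases $Q$ has cyclically reduced label. Its sides on the rails are thin, and its other two sides are taut.

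If $Q$ runs once around a cell $R$, then its side on $\beta$ has length greater than $(1-\frac16-\frac16-\frac12)|R|=|R|/6$, and the claim holds.

Otherwise take the subpaths given by Theorem~\ref{thm:greendlinger}. Each has weight at most $3$. If a subpath contains only one corner, and this corner is an end of a thin side, then its weight is at most $1$. If the corners it contains are exactly the two ends of one bridge in the quadrilateral, then it has length less than $\frac56$ of its cell, and its weight is at most $2$. These bounds give the following.
\begin{itemize}
\item If some subpath contains three or more corners, the total weight is at most $4$.
\item If some subpath contains exactly two corners, and these are the ends of a geodesic side, the total weight is at most $4$.
\item In all other cases, the subpaths containing neither end of $\sigma$ in their interior have total weight at most $3$. If no subpath contains both ends of $\sigma$, the total weight is then at most $5$.
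\end{itemize}
Since the total is at least $6$, there is a subpath of weight $3$ of the form $u^{-1}\sigma u'$, where $u,u'$ are non-trivial initial subpaths of $\beta,\beta'$. If $R$ is its cell, then $|u|>(\frac56-\frac16-\frac12)|R|=|R|/6$. This proves the claim.
\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

We will deduce Theorem~\ref{thm:main} from the following statement about finite presentations.

\begin{theorem}\label{thm:technical}
There is an absolute constant $M$ such that, for every finitely presented $C'(1/6)$ group $G$ and every finite $S\subseteq G$, one of the following holds.
\begin{enumerate}[(a)]
\item $\langle S\rangle$ is virtually cyclic.
\item Two elements of $B_S(M)$ freely generate a free semigroup.
\item There are $a,b\in B_S(M)$ such that, for every $n$, at least $4^n$ distinct elements of $G$ have the form
\[
a^{e_1}b^{e_2}\cdots a^{e_{2n-1}}b^{e_{2n}},\qquad 7\le|e_i|\le9.
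\]
\end{enumerate}
\end{theorem}

A \emph{connector} from a rail $A$ to a rail $B$ is a non-trivial path from $A$ to $B$ whose first edge is not in $A$ and whose last edge is not in $B$. The rails need not be disjoint. Every bridge is a connector.

The next proposition moves the domain of one generator by the others. It plays the role of \cite[Proposition~4.2]{ANS}, and splits the proof into cases.

\begin{prop}\label{prop:cases}
Suppose that $\langle S\rangle$ is not virtually cyclic. Then either some $c\in B_S(12K+2)$ satisfies $\tau(c)\ge1/(2K+4)$, or there are an element $a\in B_S(6K)$ with a rail $A$ and an element $h\in B_S(6K+2)$ such that one of the following holds.
\begin{enumerate}
\item The rails $A$ and $hA$ are disjoint, and no bridge between them is thin.
\item There is a thin connector from $A$ to $hA$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:classification} to a non-trivial $s\in S$. In case (i), take $c=s$. In the other cases, let $a=s^m$, and let $A$ be the cell or rail provided. The action on $\Gamma$ is free, so the stabilizer of $A$ is virtually cyclic. Hence there is $g\in S$ with $gA\ne A$. Put $B=gA$ and $b=gag^{-1}$. In case (ii), Lemma~\ref{lem:rotation} allows us to take $c=ab$.

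Suppose that $A$ is a rail, with period $L$. If $A\cap B=\emptyset$, then (1) or (2) holds with $h=g$.

Otherwise $O=A\cap B$ is connected, by convexity or by Lemma~\ref{lem:cells}. We claim that it has length less than $L$. If it contained an arc of length $L$, then $a$ would agree with $b$ or $b^{-1}$ at an end of this arc, so $a=b^{\pm1}$ by freeness. The $\langle a\rangle$--translates of the arc would then cover both $A$ and $B$, giving $A=B$. This proves the claim.

It follows that $O=A\cap B$ and $bO=bA\cap B$ are disjoint, and are joined in $B$ by an arc of length $L-|O|$. This arc is a thin connector from $A$ to $bA$. So (2) holds with $h=b$.
\end{proof}

In both of the following subsections, $A$ is a rail for $a$ with period $L$. We put $b=hah^{-1}$ and $B=hA$, so that $B$ is a rail for $b$ with the same period.

\subsection{Case 1}
In this case we produce a short word that makes definite progress in $W$.

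\begin{prop}\label{prop:case1}
Suppose that $A\cap B=\emptyset$ and that no bridge between $A$ and $B$ is thin. Then there are $1\le j,k<1000$ such that $\tau(a^jb^k)\ge1/4$.
\end{prop}

\begin{proof}
Let $\beta$ be a shortest bridge. Parametrize the rails so that $\beta$ runs from $A(0)$ to $B(0)$, and so that $a$ and $b$ increase the respective parameters by $L$. The three intervals $(JL,18JL]$, for $J\in\{1,18,18^2\}$, are disjoint. Choose $J$ so that the corresponding interval contains the absolute value of neither of the exceptional parameters in Lemma~\ref{lem:exit}.

\emph{Step 1: two geodesics.} Let $\gamma^+$ be a geodesic from $A(-6JL)$ to $B(6JL)$. By convexity of the rails, it has the form
\[
\gamma^+=A[-6JL,s^+]\cdot\beta^+\cdot B[t^+,6JL],
\]
where $\beta^+$ is a bridge. We have $|\gamma^+|\le12JL+|\beta|$ and $|\beta^+|\ge|\beta|$. Therefore $|s^+|,|t^+|\le18JL\le KL$. Lemma~\ref{lem:exit} and the choice of $J$ improve this to $|s^+|,|t^+|\le JL$. In the same way, a geodesic from $B(-6JL)$ to $A(6JL)$ has the form
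\[
\gamma^-=B[-6JL,t^-]\cdot\beta^-\cdot A[s^-,6JL],
\]
where $\beta^-$ is a bridge from $B$ to $A$ and $|s^-|,|t^-|\le JL$.

\emph{Step 2: choosing the exponents.} For $j\in\{3J,3J+1,3J+2\}$, put $\sigma_j=A[s^-,s^++jL]$. This path has length between $JL$ and $7JL$, so it is non-trivial and thin. It joins the end of $\beta^-$ to the start of $a^j\beta^+$.

Call $j$ \emph{bad} if some cell contains all of the following:
\begin{itemize}
\item the last edge of $\beta^-$, the path $\sigma_j$, and the first edge of $a^j\beta^+$;
\item a heavy terminal subpath of $\beta^-$, or a heavy initial subpath of $a^j\beta^+$.
\end{itemize}
At most one cell contains a heavy terminal subpath of $\beta^-$. If it makes $j$ bad, then it follows $A$ from $A(s^-)$ and first leaves $A$ at $A(s^++jL)$. So it accounts for at most one bad value. After translating by $a^{-j}$, the same argument applies to a heavy initial subpath of $\beta^+$. We can therefore fix a value of $j$ that is not bad.

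Likewise, fix $k\in\{3J,3J+1,3J+2\}$ that is not bad for the path $\sigma'_k=B[t^+,t^-+kL]$, which joins the end of $\beta^+$ to the start of $b^k\beta^-$. Both $j$ and $k$ are less than $1000$.

\emph{Step 3: a taut periodic path.} Put $c=a^jb^k$. The path
\[
P=\sigma_j\cdot a^j\beta^+\cdot a^j\sigma'_k\cdot c\beta^-
\]
runs from $A(s^-)$ to $cA(s^-)$. Its $\langle c\rangle$--translates form a bi-infinite path $\ell$, in which rail segments alternate with bridges. There is no backtracking, because a bridge has no edge in either of its rails. Since $j,k\le5J$, we have
\[
\sigma_j\cdot a^j\beta^+\cdot a^j\sigma'_k\subseteq a^j\gamma^+,
\qquad
a^j\sigma'_k\cdot c\beta^-\cdot c\sigma_j\subseteq c\gamma^-.
\]
Thus each bridge of $\ell$, together with the two adjacent rail segments, is a geodesic.

Let $\rho$ be a subpath of $\ell$ lying in a cell $R$. If $\rho$ has edges in at most one bridge of $\ell$, then it is a geodesic, and $|\rho|\le|R|/2$.

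Otherwise $\rho$ contains a rail segment $\sigma$ together with non-trivial parts of both adjacent bridges. Let $u,u'$ be its intersections with these bridges. Since $j$ and $k$ are not bad, $|u|,|u'|<|R|/6$. Neither $u$ nor $u'$ is a whole bridge. Indeed, every bridge has a heavy subpath, and if that subpath lies in $R$ then its length is at least $|R|/6$, by Observation~\ref{obs:heavy}. Hence $\rho=u\sigma u'$. As $\sigma$ is thin, $|\rho|<|R|/2$.

So $\ell$ is taut. The argument also shows that no cell contains two consecutive bridges together with the rail segment between them. In particular, no subpath of length $2|P|$ lies in a cell. Proposition~\ref{prop:taut} gives $\tau(c)\ge1/4$.
\end{proof}

\subsection{Case 2}
In this case we count words directly.

\begin{prop}\label{prop:case2}
Suppose that there is a thin connector from $A$ to $B$. Then, for every $n$, at least $4^n$ distinct elements have the form $a^{e_1}b^{e_2}\cdots a^{e_{2n-1}}b^{e_{2n}}$ with $7\le|e_i|\le9$.
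\end{prop}

\begin{proof}
Let $\beta$ be a thin connector, from $x\in A$ to $y\in B$. To a sequence of exponents we associate a path starting at $x$, built in \emph{stages}. Let $g$ be the product of the powers used before stage $i$.
\begin{itemize}
\item If $i$ is odd, stage $i$ follows $gA$ for a distance $|e_i|L$ from $gx$ to $ga^{e_i}x$, and then follows $ga^{e_i}\beta$.
\item If $i$ is even, stage $i$ follows $gB$ for a distance $|e_i|L$ from $gy$ to $gb^{e_i}y$, and then follows $gb^{e_i}\beta$ backwards.
\end{itemize}
Each stage is a thin rail segment followed by a thin connector, and there is no backtracking. After $2n$ stages the path ends at $a^{e_1}b^{e_2}\cdots b^{e_{2n}}x$.

Say that a cell is \emph{active} at a vertex $z$ of the path if it contains a heavy subpath ending at $z$. By Observation~\ref{obs:heavy}, at most one cell is active at $z$. We choose the exponents one at a time, using two rules.

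\emph{Rule 1: the sign.} Suppose that a cell is active at the start of the stage. It contains the last edge of the preceding connector, which is not in the new rail. Being a cycle, it contains at most one of the two rail edges at this vertex. Choose the sign of $e_i$ so that the first edge of the stage is not in this cell. If no cell is active, take $e_i>0$.

\emph{Rule 2: the absolute value.} Let $z'$ be the vertex reached after a distance $6L$ along the rail. If a cell is active at $z'$, exclude every $|e_i|\in\{7,8,9\}$ for which that cell contains the rest of the rail segment and the first edge of the following connector. The cell first leaves the rail after $z'$ at only one vertex, so at most one value is excluded.

There are at least two choices at each stage. Different choices give different paths, because one path leaves the rail at a vertex where the other continues along it. So we obtain at least $4^n$ distinct paths with $2n$ stages.

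We claim that, in any of these paths, a subpath $\rho$ lying in a cell $R$ has length less than $\frac5{12}|R|$. Suppose not. Let $\rho_1$ be what remains of $\rho$ after an initial portion of length exactly $|R|/6$ is removed; it may start inside an edge. Then $|\rho_1|\ge|R|/4$, and $R$ is active at every vertex of $\rho_1$.

By Rule 1, $\rho_1$ cannot pass from one stage into the next. So it lies in a single stage, consisting of a rail segment $\sigma$ and a connector $\beta'$. Both are thin and $|\rho_1|>|R|/6$, so $\rho_1$ contains a non-trivial part of each. By Rule 2, $\rho_1$ does not contain $z'$. Its part in $\sigma$ therefore has length less than $3L$.

On the other hand, $|\rho|>|R|/3$, so $\rho$ is not contained in the two thin paths $\sigma$ and $\beta'$. It must therefore contain all of $\sigma$. Since $\sigma$ is thin, $|R|>6|\sigma|\ge42L$. Hence
\[
|\rho_1|<3L+\frac{|R|}6<\Big(\frac1{14}+\frac16\Big)|R|<\frac{|R|}4.
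\]
This contradiction proves the claim.

By Lemma~\ref{lem:bigon} with $\alpha=\alpha'=\frac5{12}$, our paths have distinct endpoints. The corresponding group elements are therefore distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Put
\[
N=12000K,\qquad m=\lfloor10000\delta(2K+4)\rfloor+1,\qquad M=mN+2.
\]
These are absolute constants, by (W1). Assume that $\langle S\rangle$ is not virtually cyclic, and apply Proposition~\ref{prop:cases}.

If its item (2) holds, then Proposition~\ref{prop:case2} gives (c), since $a$ and $b=hah^{-1}$ have length at most $18K+4\le M$.

If its item (1) holds, then Proposition~\ref{prop:case1} gives an element $c=a^jha^kh^{-1}$ with $\tau(c)\ge1/4$ and
\[
|c|_S\le1998\cdot6K+2(6K+2)\le N+4.
\]
In fact $j,k\le3\cdot18^2+2=974$, so $|c|_S\le1950\cdot 6K+4\le N$.

Thus, unless (c) holds, there is $c\in B_S(N)$ with $\tau(c)\ge1/(2K+4)$. The group $G$ acts properly and cocompactly on the hyperbolic graph $W$. So the stabilizer of the pair of fixed points of $c$ in $\partial W$ is virtually cyclic, and some $s\in S$ does not preserve this pair. The elements $c^m$ and $sc^ms^{-1}$ lie in $B_S(M)$, have different fixed point sets, and have translation length greater than $10000\delta$. Proposition~\ref{prop:BF} gives (b).
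\end{proof}

\subsection{Applications}\label{sec:applications}
We now drop the standing assumption and prove the statements from the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varepsilon=\log2/(9M)$, and assume that $\langle S\rangle$ is not virtually cyclic.

Suppose first that the presentation is finite. In case (b) of Theorem~\ref{thm:technical}, we have $|B_S(Mn)|\ge2^n$ for all $n$. In case (c), we have $|B_S(18Mn)|\ge4^n$. Either way, Observation~\ref{obs:count} gives $|B_S(n)|\ge e^{\varepsilon n}$.

In general, represent the elements of $S$ by words in the generators, and fix $n$. Only finitely many equalities hold in $G$ between products of at most $n$ of these words and their inverses. They all follow from finitely many relators. So there is a finite subpresentation, defining a group $G'$, in which our words give a set $S'$ with $|B_{S'}(n)|=|B_S(n)|$. This subpresentation is $C'(1/6)$. The group $\langle S'\rangle$ maps onto $\langle S\rangle$, so it is not virtually cyclic. The finite case gives $|B_S(n)|\ge e^{\varepsilon n}$.
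\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ueg}]
A homomorphism maps each ball of $(H,S)$ onto the corresponding ball of the image. Apply Theorem~\ref{thm:main} to the image of $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Let $D=\operatorname{diam}(Y)$, and fix a point $x$ in the universal cover. The elements of $\pi_1(Y)$ that move $x$ by at most $2D$ form a finite generating set $S$. Each element of $B_S(n)$ moves $x$ by at most $2Dn$. By Corollary~\ref{cor:ueg}, the ball of radius $2Dn$ about $x$ contains at least $e^{\varepsilon n}$ orbit points. The volume entropy equals the exponential growth rate of this orbit count, so $h(Y)\ge\varepsilon/(2D)$.
\end{proof}

\begin{thebibliography}{ANS24}

\bibitem[AH21]{AH} C.~R. Abbott and D.~Hume, \emph{Actions of small cancellation groups on hyperbolic spaces}, Geom. Dedicata \textbf{212} (2021).

\bibitem[ANS24]{ANS} C.~R. Abbott, T.~A. Ng, and D.~Spriano, \emph{Hierarchically hyperbolic groups and uniform exponential growth}, with an appendix by R.~Gupta and H.~Petyt, Math. Z. \textbf{306} (2024); arXiv:1909.00439.

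\bibitem[Adi79]{Adi} S.~I. Adian, \emph{The Burnside problem and identities in groups}, Springer, 1979.

\bibitem[AL06]{AL} G.~N. Arzhantseva and I.~G. Lysenok, \emph{A lower bound on the growth of word hyperbolic groups}, J. London Math. Soc. (2) \textbf{73} (2006).

\bibitem[BF21]{BF} E.~Breuillard and K.~Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier \textbf{71} (2021).

\bibitem[CG19]{CG} R.~Coulon and D.~Gruber, \emph{Small cancellation theory over Burnside groups}, Adv. Math. \textbf{353} (2019).

\bibitem[CS22]{CS} R.~Coulon and M.~Steenbock, \emph{Product set growth in Burnside groups}, J. \'Ec. polytech. Math. \textbf{9} (2022).

\bibitem[GS18]{GS} D.~Gruber and A.~Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier \textbf{68} (2018).

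\bibitem[Jan20]{Jan} K.~Jankiewicz, \emph{Lower bounds on cubical dimension of $C'(1/6)$ groups}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[J\'S06]{JS} T.~Januszkiewicz and J.~\'Swi\c{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{104} (2006).

\bibitem[Kou98]{Kou} M.~Koubi, \emph{Croissance uniforme dans les groupes hyperboliques}, Ann. Inst. Fourier \textbf{48} (1998).

\bibitem[LS26]{LeS} X.~Legaspi and M.~Steenbock, \emph{Uniform growth in small cancellation groups}, 2026.

\bibitem[LS77]{LyS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Oll05]{Oll} Y.~Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Matem\'aticos \textbf{10}, 2005.

\bibitem[OP18]{OP} D.~Osajda and T.~Prytu{\l}a, \emph{Classifying spaces for families of subgroups for systolic groups}, Groups Geom. Dyn. \textbf{12} (2018).

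\bibitem[Osi04]{Osi} D.~V. Osin, \emph{Algebraic entropy of elementary amenable groups}, Geom. Dedicata \textbf{107} (2004).

\bibitem[Rip82]{Rip} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982).

\bibitem[SS26]{SS} R.~Sauer and E.~Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem[Wil04]{Wil} J.~S. Wilson, \emph{On exponential growth and uniformly exponential growth for groups}, Invent. Math. \textbf{155} (2004).

\end{thebibliography}

\end{document}
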